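\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\mathrm{Id}}

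\title{The prescribed Chern form problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we solve the prescribed Chern form equations
$$c_k(E,h)=\eta_k,\qquad 1\le k\le n,$$
for every holomorphic vector bundle $E$ of rank at least $(n+1)2^n$ over a compact K\"ahler manifold of dimension $n$. Here the $\eta_k$ are arbitrary closed real $(k,k)$-forms in the Chern classes of $E$. The rank bound is optimal up to a polynomial factor. For the top Chern form, rank $2n+1$ suffices on any compact complex manifold. On non-K\"ahler manifolds, the only obstruction in large rank concerns the second Chern form, and it disappears for all bundles exactly when the manifold has a pluriclosed metric. No positivity or stability is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be a holomorphic vector bundle of rank $r$ over a compact connected complex manifold $M$ of dimension $n\ge2$, and write $dd^c=\frac{\sq}{2\pi}\p\bp$. A Hermitian metric $h$ on $E$ has Chern forms $c_k(E,h)$. By Bott and Chern \cite{BC65}, a change of metric alters them by $dd^c$-exact forms. We say that a smooth real $(k,k)$-form $\eta$ \emph{represents} $c_k(E)$ if
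\begin{equation}\label{represent}
\eta=c_k(E,h)+dd^c\beta
\end{equation}
for some metric $h$ and some smooth real $(k-1,k-1)$-form $\beta$. If $M$ is K\"ahler, this just says that $\eta$ is closed and lies in the de Rham class $c_k(E)$. For the first Chern class of a K\"ahler manifold, Yau \cite{Yau78} proved that every representative comes from a K\"ahler metric.

\begin{theorem}\label{CY}
Every K\"ahler class on a compact K\"ahler manifold $M$ contains exactly one K\"ahler metric whose first Chern form is a given representative of $c_1(M)$.
\end{theorem}

The Ricci form of a K\"ahler metric $\om$ is also the trace $\Lambda_\om(\sq R^\om)$ of its curvature. This reading led Wang, Yang and Yau \cite{WYY26} to a Calabi--Yau theorem for vector bundles, which they extended to Hermitian manifolds with Fan \cite{FWYY26}. Xiong, Yang and Yau \cite{XYY26a,XYY26b} then obtained it, and more, from a heat flow.

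\begin{theorem}\label{WYY}
Let $(M,\om_g)$ be a compact Hermitian manifold. If $\Lambda_{\om_g}(\sq R^{h_0})>0$ for one metric $h_0$ on $E$, then each positive-definite Hermitian tensor on $E$ equals $\Lambda_{\om_g}(\sq R^{h})$ for exactly one metric $h$.
\end{theorem}

Theorem \ref{WYY} prescribes one trace of the curvature, taken with an auxiliary metric. It leaves open the question that Theorem \ref{CY} raises most directly for vector bundles: \emph{which representatives of the Chern classes are Chern forms?} In other words, given representatives $\eta_k$ of $c_k(E)$, one wants to solve
\begin{equation}\label{PCF}
c_k(E,h)=\eta_k .
\end{equation}
For $k=1$ a conformal change of $h$ does it. For $k\ge2$ the equation is fully nonlinear, and for $k<n$ it is a system.

This problem has been posed and studied by Pingali \cite{Pin14,Pin18}. Within a conformal class, the top-degree case becomes a generalized Monge--Amp\`ere equation, which can be treated under positivity assumptions. For arbitrary connections on smooth bundles of large rank there are flexibility results of Datta \cite{Dat00} for the first Pontryagin form; see also Simons--Sullivan \cite{SS10}. A Chern connection has far less freedom. The closest holomorphic result known to us is due to Pingali and Takhtajan \cite{PT14}, and it concerns virtual bundles.

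\begin{theorem}\label{PT}
Every $dd^c$-exact real $(k,k)$-form on $M$ is a difference of Chern character forms of trivial bundles with Hermitian metrics.
\end{theorem}

Our first main result solves \eqref{PCF} on a given bundle, in all degrees at once. Set
\begin{equation}\label{rnm}
r(n,m)=n+(n+1)\sum_{p=0}^{m-2}\binom np ,\qquad 2\le m\le n.
\end{equation}
Thus $r(n,2)=2n+1$, $r(3,3)=19$ and $r(n,n)<(n+1)2^n$.

\begin{thm}\label{main1}
Let $M$ be a compact K\"ahler manifold of dimension $n$, let $2\le m\le n$, and let $E$ be a holomorphic vector bundle of rank $r\ge r(n,m)$ over $M$. Then for any representatives $\eta_1,\dots,\eta_m$ of $c_1(E),\dots,c_m(E)$, there is a smooth Hermitian metric $h$ on $E$ with
$$c_k(E,h)=\eta_k,\qquad 1\le k\le m.$$
The same holds if $M$ only has a Hermitian metric $\om$ with $dd^c\om^k=0$ for $1\le k\le m-1$.
\end{thm}

The proof goes as follows. We choose a smooth subbundle $A\subset E$ that is as far as possible from being holomorphic, and multiply the metric on $A$ by $t^{-1}$. The Chern forms of the resulting metric $g_t$ are Laurent polynomials in $t$. Their expected leading terms cancel, and
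\begin{equation}\label{outline}
c_k(E,g_t)=\frac{t^{k-1}}{k-1}\,dd^c\tr\Om^{k-1}+O(t^{k-2}).
\end{equation}
Here $\Om$ is an $\End(A)$-valued $(1,1)$-form built from the second fundamental form of $A$. It depends on the metric without derivatives, and it can be made equal to any positive tensor. Hence \eqref{PCF} at $t=\infty$ is linear in the forms $\tr\Om^{k-1}$. An exterior algebra provides an explicit solution at $t=\infty$ near which these forms vary independently. A fourth-order elliptic system then deforms it to finite $t$.

For the top Chern form, a line subbundle is enough, and no assumption on $M$ is needed.

\begin{thm}\label{main2}
Let $E$ be a holomorphic vector bundle of rank $r\ge2n+1$ over a compact complex manifold $M$ of dimension $n$. Let $\eta_1$ represent $c_1(E)$, and let $\eta_n$ be any smooth real $(n,n)$-form with $\int_M\eta_n=\int_Mc_n(E)$. Then there is a smooth Hermitian metric $h$ on $E$ with $c_1(E,h)=\eta_1$ and $c_n(E,h)=\eta_n$.
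\end{thm}

In intermediate degrees the geometry of $M$ does matter. Recall that a Hermitian metric $\om$ is \emph{pluriclosed} if $dd^c\om=0$. The next result determines the compact complex manifolds on which the problem is solvable in large rank.

\begin{thm}\label{main3}
There is an integer $r_*(n)$ with the following properties, for every compact complex manifold $M$ of dimension $n$.
\begin{enumerate}
\item If $E$ has rank at least $r_*(n)$, then any representatives of the classes $c_k(E)$, $k\ne2$, are the Chern forms of a single Hermitian metric on $E$.
\item The following are equivalent:
\begin{enumerate}
\item $M$ admits a pluriclosed metric;
\item for every $E$ of rank at least $r_*(n)$, any representatives of $c_1(E),\dots,c_n(E)$ are the Chern forms of a single Hermitian metric on $E$;
\item every $dd^c$-exact real $(2,2)$-form equals $c_2(E,h)$ for some trivial bundle $E$ and some metric $h$ with $c_1(E,h)=0$.
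\end{enumerate}
\end{enumerate}
\end{thm}

A rank hypothesis cannot be avoided, and the bound \eqref{rnm} has the right size.

\begin{thm}\label{main4}
Let $K\subset\{1,\dots,n\}$, and let $E$ be a holomorphic vector bundle of rank $r$ over a compact complex manifold of dimension $n$. If
\begin{equation}\label{lower}
r^2<\sum_{k\in K}\binom{n-1}{k-1}^2,
\end{equation}
then there are representatives $\eta_k$ of $c_k(E)$, $k\in K$, for which the system \eqref{PCF} has no solution.
\end{thm}

For $K=\{1,\dots,n\}$ the right-hand side of \eqref{lower} is $\binom{2n-2}{n-1}$. So the least rank from which on Theorem \ref{main1} holds with $m=n$ is $2^{n+O(\log n)}$. For fixed $m$ it has order $n^{m-1}$: it exceeds $\binom{n-1}{m-1}$, and $r(n,m)/\binom{n-1}{m-1}\to m-1$ as $n\to\infty$.

The following consequences are immediate from Theorem \ref{main1}.

\begin{cor}\label{harmonic}
A holomorphic vector bundle of rank at least $r(n,n)$ over a compact K\"ahler manifold has a Hermitian metric whose Chern forms are all harmonic. If its rational Chern classes vanish, it has a metric whose Chern forms vanish identically.
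\end{cor}

Griffiths \cite{Gri69} proposed to obtain positive Chern forms on an ample bundle from a metric of positive curvature. Both steps of this proposal are now known to fail \cite{OAI26,Du26}. Positive Chern forms can nevertheless be constructed directly.

\begin{cor}\label{ample}
Let $E$ be an ample vector bundle of rank $r\ge2n+1$ over a projective manifold of dimension $n$. Then $E$ has a metric $h$ with $c_1(E,h)>0$ and $c_n(E,h)>0$. If $n=2$, one can also arrange that $c_1(E,h)^2-c_2(E,h)>0$.
\end{cor}

For semistable ample bundles on surfaces, metrics with positive Chern forms were found by Pingali \cite{Pin18}.

\begin{remark}
\begin{enumerate}
\item Rescaling one summand of a smooth splitting goes back to Bott--Chern \cite{BC65}, and second fundamental forms are also the source of the examples in \cite{PT14}. Our genericity condition on $A$ is modelled on the free maps of Nash \cite{Nas56,Gro86}. The use of an elliptic operator to avoid a loss of derivatives is in the spirit of G\"unther \cite{Gun89}.
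\item In contrast with Theorem \ref{WYY}, the solutions are not unique. We find one for each large $t$, and its Hermitian--Yang--Mills tensor is negative along $A$.
\item We do not settle the ranks between the bounds \eqref{lower} and \eqref{rnm}. Nor do we know whether Theorem \ref{main2} holds for $n\le r\le2n$, a range that includes the tangent bundle.
\end{enumerate}
\end{remark}

\section{Transgression formulas and the expansion of Chern forms}

Let $\Theta^h$ be the $\End(E)$-valued Chern curvature of $(E,h)$. We put
$$F^h=\frac{\sq}{2\pi}\Theta^h,\qquad \det(\Id+F^h)=\sum_kc_k(E,h),\qquad p_k(E,h)=\tr\,(F^h)^k .$$
Newton's identities give
\begin{equation}\label{newton}
c_k=\frac{(-1)^{k-1}}{k}\,p_k+\big(\text{a combination of products of at least two } p_j\big),
\end{equation}
where the indices in each product add up to $k$.

Let $h_t$ be a smooth path of metrics, and define $s_t$ by $\p_th_t(v,w)=h_t(s_tv,w)$. The formula $\p_t\Theta^{h_t}=\bp\p^{h_t}s_t$ and the Bianchi identity yield the transgression formula of \cite{BC65}:
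\begin{equation}\label{transgression}
\frac{\p}{\p t}\,p_k(E,h_t)=-k\,dd^c\tr\big(s_t\,(F^{h_t})^{k-1}\big).
\end{equation}
For $k=2$ this is the formula behind Donaldson's functional \cite{Don85} and its variant in \cite{XYY26a}. By \eqref{newton} and \eqref{transgression}, condition \eqref{represent} holds for every metric $h$ once it holds for one.

\begin{defn}
Let $(A,g_A)$ be a smooth Hermitian vector bundle. An $\End(A)$-valued form $\Om=\sq\sum\Om_{i\bar j}\,dz^i\wedge d\bar z^j$ is \emph{Hermitian} if $\Om_{i\bar j}^*=\Om_{j\bar i}$. It is \emph{positive} if, in addition,
$$\sum_{i,j}g_A(\Om_{i\bar j}v_j,v_i)>0\qquad\text{for all }0\ne\sum_j\frac{\p}{\p\bar z^j}\otimes v_j\in T^{0,1}M\otimes A .$$
\end{defn}

Thus a positive $\Om$ is the same thing as a Hermitian metric on $T^{0,1}M\otimes A$. If $\Om$ is Hermitian, then the forms $\tr\Om^k$ are real.

Fix a smooth splitting $E=A\oplus E'$, and decompose the holomorphic structure as
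$$\bp_E=\bp_0+b+b'.$$
Here $\bp_0$ is block diagonal, while $b$ and $b'$ are $(0,1)$-forms with values in $\Hom(A,E')$ and $\Hom(E',A)$. For a metric $g=g_A\oplus g'$ and $t>0$, set
\begin{equation}\label{gt}
g_t=t^{-1}g_A\oplus g',\qquad \Om(g)=\frac{\sq}{2\pi}\,b^*\wedge b .
\end{equation}
If $b=\sum b_j\,d\bar z^j$, then $\Om(g)_{i\bar j}=\frac1{2\pi}b_i^*b_j$, with adjoints taken with respect to $g$. Note that $\Om(g)$ does not change when $g$ is multiplied by a positive function.

\begin{prop}\label{expansion}
The forms $p_k(E,g_t)$ and $c_k(E,g_t)$ are Laurent polynomials in $t$, and their coefficients are smooth functions of the $2$-jet of $g$. The form $p_1(E,g_t)$ does not depend on $t$. For $k\ge2$,
\begin{align}
p_k(E,g_t)&=(-1)^{k-1}\frac{k\,t^{k-1}}{k-1}\,dd^c\tr\Om(g)^{k-1}+(\text{terms of degree}\le k-2),\label{pk}\\
c_k(E,g_t)&=\frac{t^{k-1}}{k-1}\,dd^c\tr\Om(g)^{k-1}+\sum_{j\le k-2}t^jP_{k,j}(g),\label{ck}
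\end{align}
where the $P_{k,j}$ are nonlinear differential operators of order at most two.
\end{prop}

\begin{proof}
The map $t^{-1/2}\Id_A\oplus\Id_{E'}$ is an isometric isomorphism from $(E,\bp_E,g_t)$ onto $(E,\bp_0+t^{1/2}b+t^{-1/2}b',g)$. The Chern connection of the latter is
$$\nabla_t=\nabla_0+t^{1/2}(b-b^*)+t^{-1/2}(b'-b'^*),$$
where $\nabla_0$ is the block diagonal $g$-unitary connection with $(0,1)$-part $\bp_0$. Therefore
\begin{equation}\label{Ft}
F_t:=\frac{\sq}{2\pi}\nabla_t^2=\sum_{j=-2}^2t^{j/2}F_{(j)} .
\end{equation}
Each $F_{(j)}$ is a smooth function of the $2$-jet of $g$. It is block diagonal for even $j$ and off-diagonal for odd $j$. Hence only integer powers of $t$ occur in $\tr F_t^k$ and in $\tr(\pi F_t^{k-1})$, where $\pi$ is the projection onto $A$. This proves the first assertion.

We have $F_{(2)}=-\frac{\sq}{2\pi}(b^*\wedge b+b\wedge b^*)$, whose $A$-block is $-\Om(g)$. For the path $g_t$ one has $s_t=-t^{-1}\pi$, so \eqref{transgression} becomes
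\begin{equation}\label{euler}
t\frac{\p}{\p t}\,p_k(E,g_t)=k\,dd^c\tr\big(\pi F_t^{k-1}\big).
\end{equation}
For $k=1$ the right-hand side is zero. For $k\ge2$ it has degree at most $k-1$ in $t$, and the coefficient of $t^{k-1}$ is $(-1)^{k-1}k\,dd^c\tr\Om(g)^{k-1}$. Comparing coefficients gives \eqref{pk}.

Thus $p_j$ has degree at most $j-1$ for every $j\ge1$. Each product in \eqref{newton} then has degree at most $k-2$, and \eqref{ck} follows.
\end{proof}

\section{A perturbation principle and proof of Theorem \ref{main2}}

In this section, we reduce \eqref{PCF} to a problem that does not involve $E$. Let $A$ be a smooth complex vector bundle of rank $a$ with a fixed connection. The $(0,1)$-part of this connection and $\bp_E$ induce an operator $\bp$ on $\Hom(A,E)$.

\begin{defn}
A smooth bundle map $\psi\colon A\to E$ is \emph{free} if
$$(\psi,\bp\psi)\colon A\oplus(T^{0,1}M\otimes A)\longrightarrow E$$
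is injective at every point.
\end{defn}

\begin{lemma}\label{free}
If $r\ge(n+1)a+n$, then a free map $A\to E$ exists.
\end{lemma}

\begin{proof}
The value of $(\psi,\bp\psi)$ at a point is a surjective linear function of the $1$-jet of $\psi$. The non-injective linear maps $\C^{(n+1)a}\to\C^r$ form a finite union of submanifolds of real codimension at least
$$2\big(r-(n+1)a+1\big)>2n.$$
By Thom's jet transversality theorem, a generic $\psi$ avoids them at every point of $M$.
\end{proof}

\begin{defn}\label{model}
Let $\emptyset\ne K\subset\{2,\dots,n\}$. A \emph{$K$-model} on $M$ is a smooth Hermitian vector bundle $(A,g_A)$ with a positive $\End(A)$-valued form $\Om_0$ such that:
\begin{enumerate}
\item[(M1)] $dd^c\tr\Om_0^{k-1}=0$ for all $k\in K$;
\item[(M2)] at every point of $M$, the map $\Om\mapsto(\tr\Om^{k-1})_{k\in K}$, from Hermitian $\End(A)$-valued $(1,1)$-forms to $W=\bigoplus_{k\in K}\Lambda^{k-1,k-1}_\R T^*M$, is a submersion at $\Om_0$.
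\end{enumerate}
\end{defn}

We shall invert $dd^c$ with a variant of the fourth-order Laplacian of Kodaira and Spencer \cite{KS60}. Fix a Hermitian metric on $M$ and write $D=dd^c$. On real $(k,k)$-forms with $k\ge1$, put
$$Q=\p^*\p+\bp^*\bp,\qquad \Box=DD^*+Q^2 .$$

\begin{lemma}\label{box}
The operator $\Box$ is real, self-adjoint and elliptic of order four. The image of $D$ is $L^2$-orthogonal to $\ker\Box$ and to the image of $Q$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ be the $(1,0)$-part of a real covector, and let $\gamma$ lie in the kernel of the symbol of $\Box$. Then $\xi\wedge\gamma=\bar\xi\wedge\gamma=0$, so $\gamma\in\xi\wedge\bar\xi\wedge\Lambda^{k-1,k-1}$. But $\gamma$ is also orthogonal to this subspace, hence $\gamma=0$. This proves ellipticity. The last assertion follows from $\ker\Box\subset\ker D^*$ and $QD=0$.
\end{proof}

\begin{thm}\label{perturbation}
Let $(A,g_A,\Om_0)$ be a $K$-model on $M$. Suppose that there is a free map $A\to E$, as is the case when $r\ge(n+1)a+n$. Then for any representatives $\eta_k$ of $c_k(E)$, $k\in\{1\}\cup K$, there is a smooth Hermitian metric $h$ on $E$ with $c_k(E,h)=\eta_k$ for all $k\in\{1\}\cup K$.
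\end{thm}

\begin{proof}
\emph{Step 1: a family of metrics.} Identify $A$ with its image under a free map $\psi$, and let $B$ be the image of $\bp\psi$. Choose a smooth complement $C$ and put $E'=B\oplus C$, so that $E=A\oplus E'$. For a local section $v$ of $A$, the $E'$-component of $\bp_E(\psi v)$ is $(\bp\psi)v$. Thus $b=\bp\psi$, and this is an isomorphism $T^{0,1}M\otimes A\to B$.

Every positive $\Om$ therefore defines a metric $g_B^\Om$ on $B$ by
$$g_B^\Om(b_jv,b_iw)=2\pi\,g_A(\Om_{i\bar j}v,w).$$
Fix a metric $g_C$ on $C$. Since $\eta_1$ represents $c_1(E)$, there is a metric $\delta$ on $\det E$ with first Chern form $\eta_1$. Let $g^\Om$ be the unique conformal multiple of $g_A\oplus g_B^\Om\oplus g_C$ with determinant $\delta$. By construction,
$$\Om(g^\Om)=\Om,\qquad c_1\big(E,(g^\Om)_t\big)=\eta_1\quad\text{for all }t>0 .$$

By (M2), the differential of $\Om\mapsto(\tr\Om^{k-1})_{k\in K}$ at $\Om_0$ has a smooth right inverse over $M$. Apply the inverse function theorem in the fibres. It gives a neighbourhood $U$ of the zero section of $W$ and a smooth fibre-preserving map $\beta=(\beta_k)_{k\in K}\mapsto\Om_\beta$ from $U$ to positive forms, such that
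\begin{equation}\label{param}
\tr\Om_\beta^{k-1}=\tr\Om_0^{k-1}+(k-1)\beta_k,\qquad k\in K .
\end{equation}
For a section $\beta$ of $U$ we write $g(\beta)=g^{\Om_\beta}$. Its value at $x$ is a smooth function of $x$ and $\beta(x)$.

\smallskip
\emph{Step 2: the equation.} Put $\eps=1/t$. By \eqref{ck}, \eqref{param} and (M1),
\begin{equation}\label{rescaled}
\eps^{k-1}\Big(c_k\big(E,g(\beta)_{1/\eps}\big)-\eta_k\Big)=D\beta_k+\eps\,G_k(\eps,\beta),\qquad k\in K,
\end{equation}
where
$$G_k(\eps,\beta)=\sum_{j\le k-2}\eps^{k-2-j}P_{k,j}\big(g(\beta)\big)-\eps^{k-2}\eta_k .$$
Thus $G=(G_k)_{k\in K}$ is a polynomial in $\eps$, and its coefficients are smooth functions of the $2$-jet of $\beta$.

If $\eps>0$ and $\beta$ is smooth, the left-hand side of \eqref{rescaled} is $D$-exact, because $\eta_k$ represents $c_k(E)$. So $G(\eps,\beta)$ is $D$-exact, and hence orthogonal to $\ker\Box$. The orthogonality extends to all $\eps\in\R$ because $G$ is polynomial in $\eps$. It extends to all $\beta$ of class $C^2$ by approximation.

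\smallskip
\emph{Step 3: a solution for small $\eps$.} Fix $0<\alpha<1$. Let $\mathcal C^{j}$ be the space of $C^{j,\alpha}$ sections of $\bigoplus_{k\in K}\Lambda_\R^{k,k}T^*M$ that are orthogonal to $\ker\Box$. By Lemma \ref{box} and the Schauder estimates, $\Box\colon\mathcal C^4\to\mathcal C^0$ is an isomorphism. By Step 2,
$$(\eps,\gamma)\longmapsto\Box\gamma+\eps\,G(\eps,D^*\gamma)$$
is a $C^1$ map from a neighbourhood of $(0,0)$ in $\R\times\mathcal C^4$ to $\mathcal C^0$. It vanishes at $(0,0)$, and its derivative in $\gamma$ at this point is $\Box$. The implicit function theorem gives, for small $\eps$, solutions $\gamma_\eps\in\mathcal C^4$ of
\begin{equation}\label{system}
\Box\gamma_\eps+\eps\,G(\eps,D^*\gamma_\eps)=0,
\end{equation}
with $\gamma_\eps\to0$ in $C^{4,\alpha}$ as $\eps\to0$.

\smallskip
\emph{Step 4: regularity and conclusion.} Equation \eqref{system} is a smooth nonlinear system of order four. The principal symbol of its linearization at $\gamma_\eps$ differs from that of $\Box$ by $O(\eps)$, so it is elliptic for small $\eps$. A $C^{4,\alpha}$ solution of such a system is smooth \cite{DN55}.

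Fix a small $\eps>0$ and put $\beta=D^*\gamma_\eps$. Then \eqref{system} reads
$$D\beta+\eps\,G(\eps,\beta)=-Q^2\gamma_\eps .$$
The left-hand side lies in the image of $D$, and the right-hand side lies in the image of $Q$. By Lemma \ref{box}, both vanish. In view of \eqref{rescaled}, the metric $h=g(\beta)_{1/\eps}$ has the required Chern forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
On $(n,n)$-forms, $Q=0$ and $\Box=DD^*$. Pluriharmonic functions on $M$ are constant, so $\ker\Box$ is spanned by the volume form. Hence every real $(n,n)$-form with integral zero is $D$-exact, and $\eta_n$ represents $c_n(E)$.

By Gauduchon's theorem \cite{Gau77}, $M$ has a Hermitian metric $\om$ with $dd^c\om^{n-1}=0$. Let $A$ be the trivial line bundle and $\Om_0=\om$. Wedge product with $\om^{n-2}$ is an isomorphism $\Lambda^{1,1}_\R\to\Lambda^{n-1,n-1}_\R$. So $(A,\Om_0)$ is an $\{n\}$-model with $a=1$, and Theorem \ref{perturbation} applies when $r\ge2n+1$.
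\end{proof}

\section{Proof of Theorem \ref{main1}}

The models in this section come from linear algebra on $\C^n$. Write
$$\theta^{ij}=\sq\,dz^i\wedge d\bar z^j,\qquad \om=\sum_i\theta^{ii}.$$
An \emph{invariant pair} $(A,\Om)$ consists of a finite-dimensional unitary representation $A$ of $U(n)$ and a $U(n)$-invariant Hermitian element $\Om\in\Lambda^{1,1}(\C^n)^*\otimes\End(A)$. Since $\Lambda^k\C^n$ is irreducible, there are real numbers $x_k(\Om)$ with
\begin{equation}\label{xk}
\tr\Om^k=x_k(\Om)\,\om^k,\qquad 1\le k\le n .
\end{equation}
On a Hermitian manifold $(M,\om)$, the unitary frame bundle turns an invariant pair into a Hermitian bundle with an endomorphism-valued form. We keep the notation $(A,\Om)$ for it. Identity \eqref{xk} then holds on $M$ with the same constants.

Let $e_i$ be exterior multiplication by $\p/\p z^i$ on $\Lambda^\bullet\C^n$. The $e_i$ anticommute, and $e_i^*e_j+e_je_i^*=\delta_{ij}$. Define $N_0=\Id$ and
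$$N_\ell=\sum\theta^{i_1j_1}\wedge\dots\wedge\theta^{i_\ell j_\ell}\otimes e_{i_1}\cdots e_{i_\ell}\,e_{j_\ell}^*\cdots e_{j_1}^*,$$
where all indices run from $1$ to $n$. The operators in this sum preserve each $\Lambda^p\C^n$. The form $N:=N_1$ is invariant and Hermitian, and
$$\sum_{i,j}\langle e_ie_j^*v_j,v_i\rangle=\Big|\sum_je_j^*v_j\Big|^2\ge0 .$$
Hence $N+\lambda\,\om\,\Id$ is positive for every $\lambda>0$.

The summand of $N_\ell$ is unchanged when the $i$'s or the $j$'s are permuted. Therefore
\begin{equation}\label{Nl}
N_\ell=(\ell!)^2\sum_{|I|=|J|=\ell}\theta^{IJ}\otimes e_Ie_J^* ,
\end{equation}
where $I$ and $J$ are increasing, $e_I=e_{i_1}\cdots e_{i_\ell}$, and the forms $\theta^{IJ}=\theta^{i_1j_1}\wedge\dots\wedge\theta^{i_\ell j_\ell}$ are a basis of $\Lambda^{\ell,\ell}$.

\begin{lemma}\label{recursion}
One has $N\wedge N_\ell=N_{\ell+1}-\ell\,\om\wedge N_\ell$.
\end{lemma}

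\begin{proof}
Write $N=\sum\theta^{ij}\otimes e_ie_j^*$. The anticommutation relations give
$$e_ie_j^*\,e_{i_1}\cdots e_{i_\ell}=e_{i_1}\cdots e_{i_\ell}\,e_ie_j^*+\sum_{q=1}^\ell\delta_{ji_q}\,e_{i_1}\cdots e_{i_{q-1}}\,e_i\,e_{i_{q+1}}\cdots e_{i_\ell}.$$
The first term on the right contributes $N_{\ell+1}$. Since $\sum_j\theta^{ij}\wedge\theta^{jj_q}=-\om\wedge\theta^{ij_q}$, each of the other $\ell$ terms contributes $-\om\wedge N_\ell$.
\end{proof}

\begin{prop}\label{exterior}
Let $A_m=\bigoplus_{p=0}^{m-2}\Lambda^p\C^n$ and $\Om_m=(N+\om\,\Id)|_{A_m}$. Then $(A_m,\Om_m)$ is a positive invariant pair that satisfies \emph{(M2)} for $K=\{2,\dots,m\}$.
\end{prop}

\begin{proof}
The operators $e_Ie_J^*$ with $|I|=|J|=\ell$ vanish on $\Lambda^p\C^n$ for $p<\ell$, and they are the matrix units on $\Lambda^\ell\C^n$. Those with $0\le\ell\le m-2$ are therefore linearly independent on $A_m$. By \eqref{Nl}, the map
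$$\End(A_m)\longrightarrow\bigoplus_{\ell=0}^{m-2}\Lambda^{\ell,\ell},\qquad s\longmapsto\big(\tr(sN_\ell)\big)_\ell$$
is surjective. By Lemma \ref{recursion} and induction, $\Om_m^\ell-N_\ell$ is a linear combination of the forms $\om^{\ell-j}\wedge N_j$ with $j<\ell$. So the map $s\mapsto(\tr(s\,\Om_m^\ell))_\ell$ is surjective as well. It takes adjoints to complex conjugates, hence it maps the Hermitian endomorphisms onto the real forms.

Let $k\in K$, and let $\alpha$ and $\varphi$ be real forms of types $(1,1)$ and $(k-2,k-2)$. Choose a Hermitian $s$ with $\tr(s\,\Om_m^{k-2})=\varphi$ and $\tr(s\,\Om_m^\ell)=0$ for the other $\ell\le m-2$. At $\Om_m$, the derivative of $\tr\Om^{j-1}$ in the direction $\alpha\otimes s$ is
$$(j-1)\,\alpha\wedge\tr(s\,\Om_m^{j-2}),\qquad j\in K.$$
This equals $(k-1)\,\alpha\wedge\varphi$ for $j=k$ and vanishes for $j\ne k$. Such products span $\Lambda^{k-1,k-1}_\R$, which proves (M2).
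\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\om$ be a Hermitian metric on $M$ with $dd^c\om^k=0$ for $1\le k\le m-1$, for example a K\"ahler metric. Transplant $(A_m,\Om_m)$ to $(M,\om)$. Condition (M1) follows from \eqref{xk}, and (M2) is Proposition \ref{exterior}. So we have a $\{2,\dots,m\}$-model of rank $a=\sum_{p=0}^{m-2}\binom np$. Since $r(n,m)=(n+1)a+n$, Theorem \ref{perturbation} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main3}}

If $\om$ is merely pluriclosed, the forms $\om^k$ with $k\ge2$ need not be $dd^c$-closed. We therefore look for a model in which $\tr\Om^k=0$ for these $k$. This is possible because positivity of $\Om$ fixes the sign of $x_1(\Om)$ only.

\begin{lemma}\label{sign}
For each $2\le k\le n$, there is a positive invariant pair $(A,\Om)$ with $x_k(\Om)<0$.
\end{lemma}

\begin{proof}
By Lemma \ref{recursion}, $N^k=\sum_\ell a_{k\ell}\,\om^{k-\ell}\wedge N_\ell$, where $a_{00}=1$ and $a_{k+1,\ell}=a_{k,\ell-1}-\ell a_{k\ell}$. The polynomials $f_k(\lambda)=\sum_\ell a_{k\ell}\,\ell!\,\lambda^\ell$ then satisfy
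\begin{equation}\label{fk}
f_0=1,\qquad f_{k+1}=\lambda f_k-\lambda(1-\lambda)f_k' .
\end{equation}
In particular, $f_k$ has leading coefficient $k!$, and $f_k(0)=0$ for $k\ge1$.

By \eqref{Nl}, the trace of $N_\ell$ on $\Lambda^p\C^n$ is $\ell!\binom{n-\ell}{p-\ell}\om^\ell$. For $y\in\R$ and $\lambda=e^y/(1+e^y)$, it follows that
\begin{equation}\label{generating}
\sum_{p=0}^ne^{py}\,x_k\big(N|_{\Lambda^p\C^n}\big)=(1+e^y)^nf_k(\lambda).
\end{equation}
Put $u_k(y)=(1-\lambda)f_k(\lambda)$. Since $d\lambda/dy=\lambda(1-\lambda)$, the recursion \eqref{fk} says that $u_k=-du_{k-1}/dy$. For $k\ge2$, the function $u_{k-1}$ is not identically zero and tends to $0$ as $y\to\pm\infty$. So $u_k$ takes a negative value. By \eqref{generating}, $x_k(N|_{\Lambda^p\C^n})<0$ for some $p$. Adding a small positive multiple of $\om\,\Id$ makes this pair positive and keeps $x_k<0$.
\end{proof}

\begin{prop}\label{traceless}
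There is a positive invariant pair $(A_*,\Om_*)$ that satisfies \emph{(M2)} for $K=\{2,\dots,n\}$ and has $x_k(\Om_*)=0$ for $2\le k\le n-1$.
\end{prop}

\begin{proof}
For $n=2$ take $(A_2,\Om_2)$. Let $n\ge3$, and let $\mathcal S\subset\R^{n-2}$ be the set of vectors $(x_2(\Om),\dots,x_{n-1}(\Om))$ of positive invariant pairs. Direct sums show that $\mathcal S$ is closed under addition. We claim that $\mathcal S=\R^{n-2}$.

First, $\mathcal S$ has non-empty interior. Indeed, the pairs $(\C,\lambda\om)$ show that it contains the vectors $(\sum_{j=1}^{n-2}\lambda_j^k)_k$ with all $\lambda_j>0$. The Jacobian of this map is non-singular when the $\lambda_j$ are distinct.

Next, no non-zero linear form $\sum\mu_kx_k$ is non-negative on $\mathcal S$. Otherwise, let $k$ be the largest index with $\mu_k\ne0$. Replace $\Om$ by $\lambda\Om$ and let $\lambda\to\infty$. This gives $\mu_kx_k\ge0$ on $\mathcal S$. But $x_k$ takes both signs, by the pair $(\C,\om)$ and Lemma \ref{sign}.

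Consequently, finitely many vectors of $\mathcal S$ generate $\R^{n-2}$ as a convex cone. Rounding coefficients up to positive integers, we see that every point of $\R^{n-2}$ lies within a fixed distance $\rho$ of $\mathcal S$. Adding a small ball in $\mathcal S$ to itself many times, we also find a closed ball of radius $\rho$ in $\mathcal S$, with some centre $y$. Given $x\in\R^{n-2}$, choose $v\in\mathcal S$ with $|x-y-v|\le\rho$. Then $x-v\in\mathcal S$, so $x\in\mathcal S$. The claim follows.

Now choose a positive invariant pair $(A,\Om)$ with $x_k(\Om)=-x_k(\Om_n)$ for $2\le k\le n-1$, and let $(A_*,\Om_*)$ be its direct sum with $(A_n,\Om_n)$. Condition (M2) holds because one may vary the block $\Om_n$ alone.
\end{proof}

The obstruction in degree two is a pointwise form of the fact that a flat metric minimizes Donaldson's functional \cite{Don85}.

\begin{lemma}\label{obstruction}
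For every Hermitian metric $h$ on a trivial holomorphic bundle $E$ over $M$, there is a smooth semipositive $(1,1)$-form $\sigma$ with $p_2(E,h)=-2\,dd^c\sigma$.
\end{lemma}

\begin{proof}
We use induction on the rank. For the metric $e^{-\phi}$ on the trivial line bundle,
$$p_2=(dd^c\phi)^2=-dd^c\Big(\frac{\sq}{2\pi}\,\p\phi\wedge\bp\phi\Big).$$
In rank $r\ge2$, let $E'\subset E$ be spanned by the first $r-1$ vectors of the trivializing frame, and let $A$ be its $h$-orthogonal complement. Apply Proposition \ref{expansion} with $g=h$. Since $E'$ is holomorphic, $b'=0$, so no negative powers of $t$ occur in \eqref{Ft}. Moreover, $\nabla_0$ is the direct sum of the Chern connections of $E/E'$ and $E'$. Hence \eqref{pk} at $t=1$ gives
$$p_2(E,h)=p_2(E/E')+p_2(E')-2\,dd^c\tr\Om(h).$$
The form $\tr\Om(h)$ is semipositive, and both $E'$ and $E/E'$ are trivial. This completes the induction.
\end{proof}

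\begin{proof}[Proof of Theorem \ref{main3}]
Put $r_*(n)=(n+1)\dim A_*+n$, which depends only on $n$.

(1) For $n=2$ only $c_1$ is involved, and a conformal change suffices. For $n\ge3$, transplant $(A_*,\Om_*)$ to $M$ with any Hermitian metric. Then $\tr\Om_*^{k-1}=0$ for $3\le k\le n$. So we have a $\{3,\dots,n\}$-model, and Theorem \ref{perturbation} applies.

(2) Suppose that (a) holds, and transplant $(A_*,\Om_*)$ with a pluriclosed metric $\om$. Then also $dd^c\tr\Om_*=x_1(\Om_*)\,dd^c\om=0$. So we have a $\{2,\dots,n\}$-model, and Theorem \ref{perturbation} gives (b). Clearly (b) implies (c).

Suppose that (c) holds, and let $\om$ be any Hermitian metric on $M$. There is a metric $h$ on a trivial bundle $E$ with $c_1(E,h)=0$ and $c_2(E,h)=-dd^c\om$. By Lemma \ref{obstruction},
$$c_2(E,h)=-\tfrac12\,p_2(E,h)=dd^c\sigma,\qquad\sigma\ge0 .$$
Hence $\om+\sigma$ is a pluriclosed metric.
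\end{proof}

\section{Rank bounds, further generalizations and examples}

We first prove the lower bound for the rank. The argument is a count of jets, as in the isometric embedding problem \cite{Gro86}.

\begin{proof}[Proof of Theorem \ref{main4}]
Choose holomorphic coordinates centred at a point $x$, and trivialize $E$ near $x$. Let $\ell\ge0$. To a tuple $(\eta_k)_{k\in K}$ of real $(k,k)$-forms, associate the $\ell$-jets at $x$ of the coefficients of
$$\theta^{11}\wedge\theta^{IJ},\qquad I,J\subset\{2,\dots,n\},\quad|I|=|J|=k-1,$$
in $\eta_k$. These jets lie in a real vector space $V_\ell$ of dimension
$$\binom{2n+\ell}{2n}\sum_{k\in K}\binom{n-1}{k-1}^2 .$$

Every element of $V_\ell$ comes from representatives of the Chern classes. To see this, add $dd^c\beta_k$ to a fixed representative, where $\beta_k=\sum f_{IJ}\theta^{IJ}$ near $x$, with polynomials $f_{IJ}=\overline{f_{JI}}$. The coefficient of $\theta^{11}\wedge\theta^{IJ}$ changes by $\frac1{2\pi}\p_1\bp_1f_{IJ}$, and $\p_1\bp_1$ is surjective on polynomials.

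On the other hand, the element of $V_\ell$ associated with $(c_k(E,h))_{k\in K}$ is a smooth function of the $(\ell+2)$-jet of $h$ at $x$. These jets form a manifold of dimension $r^2\binom{2n+\ell+2}{2n}$. By \eqref{lower}, this is less than $\dim V_\ell$ for large $\ell$. The Chern forms of metrics then fill only a set of measure zero in $V_\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
Choose a K\"ahler form $\om\in c_1(E)$, and put $\kappa=\int_Mc_n(E)\big/\int_Mc_1(E)^n$. By \cite{FL83}, $\kappa>0$, and $\kappa<1$ when $n=2$. Apply Theorem \ref{main2} with $\eta_1=\om$ and $\eta_n=\kappa\,\om^n$.
\end{proof}

\begin{remark}
Apart from the invariance of the class, the proof of Theorem \ref{perturbation} uses only that the coefficient of $p_k$ in \eqref{newton} is non-zero. So in that theorem, and in Theorems \ref{main1} and \ref{main2}, the Chern forms may be replaced by the Chern character forms or by the Segre forms.
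\end{remark}

\begin{example}
The bound \eqref{lower} can be almost attained. Let $M$ be a complex torus of dimension $n$. Choose characters $e^{\sq\phi_1},\dots,e^{\sq\phi_n}$ of $M$ such that the constant forms $\bp\phi_i$ are linearly independent. The section
$$\psi=\big(1,e^{\sq\phi_1},\dots,e^{\sq\phi_n}\big)$$
is a free map from the trivial line bundle to $\mathcal O_M^{\,n+1}$. A flat K\"ahler form is a $\{2\}$-model. By Theorem \ref{perturbation}, any exact real forms of types $(1,1)$ and $(2,2)$ are the first two Chern forms of a metric on $\mathcal O_M^{\,n+1}$. By Theorem \ref{main4}, this fails for $\mathcal O_M^{\,n-1}$.
\end{example}

\begin{example}
Let $3\le k\le n-2$. Then $\binom{n-1}{k-1}>n$. By Theorem \ref{main4}, every compact complex manifold $M$ of dimension $n$ has a representative of $c_k(M)$ that is not the $k$-th Chern form of any Hermitian metric on $M$. So the literal analogue of Theorem \ref{CY} fails in these degrees, even if non-K\"ahler metrics are allowed.
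\end{example}

\begin{example}
The Iwasawa threefold has a holomorphic coframe with $d\varphi^1=d\varphi^2=0$ and $d\varphi^3=-\varphi^1\wedge\varphi^2$. The non-zero semipositive form
$$\varphi^1\wedge\varphi^2\wedge\bar\varphi^1\wedge\bar\varphi^2=-\p\bp\big(\varphi^3\wedge\bar\varphi^3\big)$$
is $dd^c$-exact. Pairing it with a Hermitian metric shows that no metric is pluriclosed. By Theorem \ref{main2}, the pair $(c_1,c_3)$ can be prescribed on every bundle of rank at least $7$. By Theorem \ref{main3}, the pair $(c_1,c_2)$ cannot be prescribed on any trivial bundle, however large its rank.
\end{example}

\end{document}
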